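\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbG}{\mathbb G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{On the poles of the complete Langlands-Shahidi $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a globally generic cuspidal representation of a maximal Levi subgroup of a quasi-split group over a number field. We prove that, at every place, Shahidi's $L$-factors give the exact poles of the local intertwining integrals in $\Re(s)\ge 0$, and that the normalized intertwining operators are holomorphic and non-zero there. This establishes the local hypothesis of Kim and of Gelbart-Shahidi for all groups. We also prove that every complete Langlands-Shahidi $L$-function has finitely many poles, and is entire unless $\pi$ is self-conjugate. For the degree $27$ $L$-function of $E_6$ we obtain the full holomorphy conjecture: the complete $L$-function has at most simple poles, at $s=0$ and $s=1$.
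\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be a number field with adele ring $\bbA$, let $G$ be a quasi-split connected reductive group over $k$, and let $P=MN$ be a standard maximal parabolic subgroup. Let $\pi=\otimes_v\pi_v$ be a globally generic unitary cuspidal representation of $M(\bbA)$. The adjoint action of ${}^LM$ on the Lie algebra of ${}^LN$ has irreducible constituents $r_1,\dots,r_m$. Shahidi (\cite{Sha90}) defined local factors at all places for which the complete $L$-function $L(s,\pi,r_i)=\prod_vL(s,\pi_v,r_i)$ is meromorphic and satisfies
\begin{equation}\label{E:FE}
L(s,\pi,r_i)=\epsilon(s,\pi,r_i)L(1-s,\pi^\vee,r_i).
\end{equation}
Langlands' conjectures predict in addition that the poles are finite in number, and that they lie on the edges of the critical strip.

The first obstacle is local. Shahidi's factors are read off from $\gamma$-factors and Langlands data, whereas a global integral only controls the g.c.d.\ of its local integrals. A pole of $L(s,\pi_v,r_i)$ that no local integral attains could survive in the complete $L$-function, and at a finite place it comes with infinitely many translates. This is the motivation for the comparison theorems of Ikeda (\cite{Ike92}), Kaplan (\cite{Kap13}), Yamana (\cite{Yam14}) and, for ${\rm SO}_5\times{\rm GL}_2$, Cheng (\cite{Che21}). Each of them concerns a particular family of zeta integrals. The local integrals that are available for \emph{every} pair $(G,M)$ are the intertwining integrals. For these, the required comparison has been a standing hypothesis in the general theory. In this note we prove it for all $(G,M)$ and all places, and we draw the global consequences.

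\subsection{Main Results}

\subsubsection{Local factors via intertwining integrals}
Let $\tilde\alpha\in\fa_M^*$ be the fundamental weight attached to $P$, and number the $r_i$ so that $\tilde\alpha$ acts on $r_i$ by $i$. Let $J(s,\pi_v)$ be the standard intertwining operator from ${\rm Ind}_P^G(\pi_{v,s\tilde\alpha})$ to ${\rm Ind}_{\bar P}^G(\pi_{v,s\tilde\alpha})$. Up to $\epsilon$-factors, its Langlands-Shahidi normalization is
\[
R(s,\pi_v)=\prod_{i=1}^m\frac{L(1+is,\pi_v,r_i)}{L(is,\pi_v,r_i)}\cdot J(s,\pi_v).
\]

\begin{thm}\label{T:local}
Let $v$ be any place of $k$, finite or archimedean.
\begin{enumerate}
\item Each $L(s,\pi_v,r_i)$ is holomorphic for $\Re(s)\ge 1$.
\item The operators $R(s,\pi_v)$ and $\prod_iL(is,\pi_v,r_i)^{-1}J(s,\pi_v)$ are holomorphic and non-zero at every point of $\Re(s)\ge 0$.
\end{enumerate}
Thus, in this half-plane, $\prod_iL(is,\pi_v,r_i)$ is the g.c.d.\ of the intertwining integrals.
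\end{thm}

\begin{Remark}
The assertion about $R(s,\pi_v)$ in the smaller region $\Re(s)\ge\frac12$ is the hypothesis (5.1) of \cite{Sha02}, often called Assumption A. It has been verified case by case for most pairs $(G,M)$; see \cite{Kim05}, \cite{KK11} and \cite[Remark 3.7]{FL17}. Those proofs start from bounds for the exponents of $\pi_v$. To our knowledge they do not reach, for instance, arbitrary ramified components when $M$ has a factor of type $E_6$ or $E_7$. At unramified places, (1) goes back to \cite{Sha88}.

The theorem does not follow from the unitarity and genericity of $\pi_v$ alone. For $G=G_2$ with $r_1$ the adjoint cube, (1) fails for a complementary series of ${\rm GL}_2$ with exponent between $\frac13$ and $\frac12$.
\end{Remark}

\subsubsection{Complete $L$-functions}
Let $A_M$ be the split center of $M$, and let $z:\bbG_m\to A_M\cap G_{\rm der}$ be the primitive cocharacter with $\langle\tilde\alpha,z\rangle>0$. Put $\omega=\omega_\pi\circ z$, where $\omega_\pi$ is the central character. We call $\pi$ \emph{normalized} if the Hecke character $\omega$ is trivial on the diagonal $\bbR_{>0}\subset\bbA^\times$. This can always be arranged by an imaginary shift of $s$. Let $w=w_0^Gw_0^M$. We call $\pi$ \emph{self-conjugate} if $wMw^{-1}=M$ and $w\pi\cong\pi$. In that case $\omega^2=1$, because $w$ inverts $z$.

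\begin{thm}\label{T:global}
Suppose that $\pi$ is normalized, and let $1\le i\le m$.
\begin{enumerate}
\item The complete $L$-function $L(s,\pi,r_i)$ has finitely many poles, all of them real. Away from them it is bounded in vertical strips.
\item If $\pi$ is not self-conjugate, then $L(s,\pi,r_i)$ is entire and has no zeros in $\Re(s)\ge1$.
\end{enumerate}
\end{thm}

\begin{Remark}
This covers, for example, the degree $56$ $L$-function of $E_7$, the degree $54$ $L$-function of $E_6\times{\rm GL}_2$, and the half-spin $L$-functions of degrees $16$, $32$ and $64$. Finiteness of poles in certain cases was proved in \cite{Sha88}. Under Assumption A, finiteness, boundedness and entireness after a highly ramified twist were obtained in \cite{Kim99} and \cite{GS01}; see \cite[Section 5]{Sha02}. For boundedness we simply feed Theorem \ref{T:local} into \cite{GS01}.
\end{Remark}

\subsubsection{The standard $L$-function of $E_6$}
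Let $H={\rm GE}_6$ be the Levi subgroup of type $E_6$ in the split simply connected group $E_7$. Here $m=1$, and $r=r_1$ identifies $\hat H$ with $\bbC^\times\cdot E_6(\bbC)\subset{\rm GL}_{27}(\bbC)$. Representations of the split adjoint group $E_6$, twisted by Hecke characters, are included by pull-back.

\begin{thm}\label{T:E6}
Let $\pi$ be a normalized globally generic unitary cuspidal representation of $H(\bbA)$. Then the complete $L$-function $L(s,\pi,r)$ is holomorphic on $\bbC$, except for possible simple poles at $s=0$ and $s=1$.
\end{thm}

\begin{Remark}
Ginzburg (\cite{Gin95}) constructed a Rankin-Selberg integral for the partial $L$-function and used it to study its poles. Theorem \ref{T:E6} includes the ramified and archimedean factors, assumes no temperedness, and is independent of that integral. For general $(G,M)$ and self-conjugate $\pi$, we do not prove that the real poles allowed by Theorem \ref{T:global} are confined to $0$ and $1$.
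\end{Remark}

\subsection{Idea of the proof}
Usually Assumption A is proved first and the global results are deduced from it. We go in the other direction. To bound the poles of the $L$-functions one does not need $R(s,\pi_v)$ to be holomorphic, only that it has no \emph{zeros}. This holds for every generic representation and every $s$. The proof uses the factorization through the long intertwining operator by which Zhang (\cite{Zha97}, see also \cite{Kim00}) deduced non-vanishing from holomorphy. We thus control the complete $L$-functions first. Following Kim (\cite{Kim99}), we then destroy self-conjugacy by a twist, chosen to be trivial at $v$. This forces the local factors at $v$ to be holomorphic for $\Re(s)\ge1$, in the spirit of \cite{Sha88} and \cite{Kim05}. The holomorphy of $R(s,\pi_v)$ comes last. The theorems of Heiermann-Opdam (\cite{HO13}) and Heiermann-Mui\'c (\cite{HM07}) are essential inputs.

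For Theorem \ref{T:E6} we use the strategy of Kim and Shahidi (\cite{KS99}, \cite{Kim00}) of excluding a pole by local unitarity. It fails on $E_7$, where the complementary series can extend up to $s=1$. We therefore take a second residue, on $E_8$, along the pole of the Dedekind zeta function. The resulting spherical representations are not unitary, even when $\pi_v$ is not tempered.

\subsection{Contents of the note}
The local lemmas are in \S\ref{S:local}, and the global induction is in \S\ref{S:global}. In \S\ref{S:E8} we construct the residue on $E_8$ and prove the non-unitarity statement. The three theorems are deduced in \S\ref{S:proof}.

\subsection{Conventions}
Induction is normalized. For a Levi subgroup $M$, we write $\cP(M)$ for the set of parabolic subgroups with Levi factor $M$, and $\Sigma(P)$ for the set of reduced roots of $A_M$ in $P$. We put $\Sigma(P'|P)=\Sigma(P)\smallsetminus\Sigma(P')$. The twist of $\sigma$ by $\la\in\fa_{M,\bbC}^*$ is $\sigma_\la$. Our $r_i$ are the representations that occur in the constant term, so they are the $\tilde r_i$ of \cite{Sha90}.

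Induced representations are realized on fixed spaces of functions on a maximal compact subgroup $K$. Holomorphy of an operator refers to its $K$-finite matrix coefficients. A meromorphic family of operators \emph{has a zero} at $s_0$ if all these coefficients vanish at $s_0$. The symbol $\doteq$ means equality up to a nowhere vanishing entire scalar function. Finally, $S$ is a finite set of places, containing the archimedean ones, outside which all data are unramified, and $L^S$ is the partial $L$-function. We often use that local $L$-factors have no zeros.

\section{Intertwining Integrals and Local Factors}\label{S:local}
In this section $G$ is a quasi-split connected reductive group over a local field $F$ of characteristic zero.

\subsection{Tempered data}

\subsubsection{Normalized operators}
Let $M_1$ be a Levi subgroup and let $\tau$ be an irreducible tempered generic representation of $M_1(F)$. For $Q,Q'\in\cP(M_1)$ put $I_Q(\la)={\rm Ind}_Q^G(\tau_\la)$. Let $J_{Q'|Q}(\la):I_Q(\la)\to I_{Q'}(\la)$ be the standard intertwining operator.

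A reduced root $\beta$ of $A_{M_1}$ determines a Levi subgroup $M_\beta$ in which $M_1$ is maximal, and hence representations $r_{\beta,1},r_{\beta,2},\dots$ of ${}^LM_1$. Put
\[
\cL_\beta(x,\la)=\prod_jL(x,\tau_\la,r_{\beta,j})=\prod_jL(x+j\la_\beta,\tau,r_{\beta,j}),
\]
where $\la_\beta$ is a fixed positive multiple of $\langle\la,\beta^\vee\rangle$. Define
\[
R_{Q'|Q}(\la)=\prod_{\beta\in\Sigma(Q'|Q)}\frac{\cL_\beta(1,\la)}{\cL_\beta(0,\la)}\cdot J_{Q'|Q}(\la).
\]

\subsubsection{Known results}
We use the following four facts.
\begin{itemize}
\item[(L1)] $L(s,\tau,r_{\beta,j})$ is holomorphic for $\Re(s)>0$. For $p$-adic $F$ this is \cite[Theorem 1.1]{HO13}. For archimedean $F$ these are Artin factors of tempered parameters (\cite{Sha85}).
\item[(L2)] $R_{Q''|Q'}(\la)R_{Q'|Q}(\la)\doteq R_{Q''|Q}(\la)$ for all $Q,Q',Q''$. If $\Sigma(Q'|Q)=\{\beta\}$, then $R_{Q'|Q}(\la)$ is induced from the corresponding operator for $M_\beta$, and it is holomorphic and invertible where $\Re(\la_\beta)=0$ (\cite[Theorem 7.9]{Sha90}, \cite[Sections 2, 3]{Art89}).
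\item[(L3)] If $\Sigma(Q)=\{\beta\}$, there are Whittaker functionals $\Omega_Q(\la)$ on $I_Q(\la)$ and $\Omega_{\bar Q}(\la)$ on $I_{\bar Q}(\la)$, entire and nowhere zero, such that
\[
\Omega_{\bar Q}(\la)\circ R_{\bar Q|Q}(\la)\doteq\frac{\cL_\beta(1,\la)}{\cL_{-\beta}(1,\la)}\,\Omega_Q(\la).
\]
This is the expression of the local coefficient as a product of $\gamma$-factors (\cite{Sha81}, \cite{Sha85}, \cite[Theorem 3.5]{Sha90}).
\item[(L4)] If the Langlands quotient of a standard module is generic, then the standard module is irreducible and its tempered datum is generic (\cite{Vog78}, \cite{HM07}, \cite[Corollary 1.2]{HO13}).
\end{itemize}
By (L2), $R_{Q'|Q}$ is a product of rank one operators, one for each $\beta\in\Sigma(Q'|Q)$.

\begin{lm}\label{L:dominant}
If $\Re(\la_\beta)\ge0$ for all $\beta\in\Sigma(Q'|Q)$, then $R_{Q'|Q}$ is holomorphic at $\la$. If $\Re(\la_\beta)\ge0$ for all $\beta\in\Sigma(Q)$, then $R_{\bar Q|Q}(\la)\ne0$.
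\end{lm}

\begin{proof}
The first assertion reduces to rank one. For $\Re(\la_\beta)=0$ it is part of (L2). For $\Re(\la_\beta)>0$ the intertwining integral converges, and the normalizing factor is finite and non-zero by (L1).

For the second, choose $Q'$ with $\Sigma(Q'|Q)=\{\beta\in\Sigma(Q)\mid\Re(\la_\beta)>0\}$. By induction in stages, $I_Q(\la)$ is a direct sum of standard modules, and $J_{Q'|Q}(\la)$ maps it onto the sum of their Langlands quotients. Hence $R_{Q'|Q}(\la)\neq0$. The remaining factor $R_{\bar Q|Q'}(\la)$ is invertible by (L2).
\end{proof}

\subsection{A key lemma}
The next lemma allows the operator to have poles, and it puts no bound on $\nu$.

\begin{lm}\label{L:key}
Let $\nu,\mu\in\fa^*_{M_1,\bbC}$, with $\mu_\beta\ne0$ for all $\beta\in\Sigma(Q'|Q)$. Then the meromorphic family $s\mapsto R_{Q'|Q}(\nu+s\mu)$ has no zeros in $\bbC$.
\end{lm}

\begin{proof}
The line $\nu+\bbC\mu$ is not contained in a singular hyperplane of $R_{Q'|Q}$, so the family is defined. Fix $s_0$ and put $\la^0=\nu+s_0\mu$. Choose $Q_+\in\cP(M_1)$ whose closed positive chamber contains $\Re(\la^0)$, and let $Q_-$ be its opposite. By (L2),
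\begin{equation}\label{E:factor}
R_{Q_-|Q_+}(\la)\doteq R_{Q_-|Q'}(\la)\,R_{Q'|Q}(\la)\,R_{Q|Q_+}(\la).
\end{equation}
Both $\Sigma(Q|Q_+)$ and $\Sigma(Q_-|Q')$ are contained in $\Sigma(Q_+)$. By Lemma \ref{L:dominant}, the two outer operators on the right are holomorphic near $\la^0$, and the left side is holomorphic and non-zero at $\la^0$. Restrict \eqref{E:factor} to the line. On each $K$-type it is an identity of finite matrices. If the middle operator had a zero at $s_0$, the left side would vanish at $\la^0$.
\end{proof}

We also need to know where poles can occur.

\begin{lm}\label{L:poles}
If $\cL_\beta(1,\cdot)$ is finite at $\la$ for every $\beta\in\Sigma(Q'|Q)$, then $R_{Q'|Q}$ is holomorphic at $\la$.
\end{lm}

\begin{proof}
We may assume $G=M_\beta$ and $Q'=\bar Q$. By Lemma \ref{L:dominant} we may also assume $\Re(\la_\beta)<0$. Then $I_{\bar Q}(\la)$ is a standard module. The reverse operator $R_{Q|\bar Q}$ is holomorphic at $\la$, and its image is the Langlands quotient. By (L3) for $-\beta$,
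\[
\Omega_Q(\la)\circ R_{Q|\bar Q}(\la)\doteq\frac{\cL_{-\beta}(1,\la)}{\cL_\beta(1,\la)}\,\Omega_{\bar Q}(\la).
\]
The right side is non-zero by hypothesis. So the Langlands quotient is generic, and $I_{\bar Q}(\la)$ is irreducible by (L4). Thus $R_{Q|\bar Q}(\la)$ is injective, and hence invertible on every $K$-type. By (L2), $R_{\bar Q|Q}\doteq R_{Q|\bar Q}^{-1}$ is holomorphic at $\la$.
\end{proof}

\subsection{Generic data}
Let $M$ be any Levi subgroup, let $\sigma$ be an irreducible generic representation of $M(F)$, and let $P,P'\in\cP(M)$. By (L4), $\sigma\cong{\rm Ind}_{Q_M}^M(\tau_\nu)$ with $Q_M$ a parabolic subgroup of $M$ and $(M_1,\tau)$ as above. Put $Q=Q_MN_P$ and $Q'=Q_MN_{P'}$. Induction in stages identifies $J_{P'|P}(\sigma_\la)$ with $J_{Q'|Q}(\nu+\la)$.

Let $r_{P'|P}$ be the part of the adjoint action of ${}^LM$ that belongs to $\Sigma(P'|P)$. By the definition of Shahidi's factors through Langlands data (\cite[Section 7]{Sha90}),
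\[
L(x,\sigma_\la,r_{P'|P})=\prod_{\beta\in\Sigma(Q'|Q)}\cL_\beta(x,\nu+\la).
\]
Hence the normalized operator
\[
R_{P'|P}(\sigma_\la)=\frac{L(1,\sigma_\la,r_{P'|P})}{L(0,\sigma_\la,r_{P'|P})}J_{P'|P}(\sigma_\la)
\]
equals $R_{Q'|Q}(\nu+\la)$.

\begin{prop}\label{P:local}
Let $\la\in\fa^*_{M,\bbC}$, and let $\mu\in\fa_M^*$ be strictly dominant for $P$.
\begin{enumerate}
\item The family $s\mapsto R_{P'|P}(\sigma_{\la+s\mu})$ has no zeros.
\item If $L(x,\sigma_\la,r_{P'|P})$ is finite at $x=1$, then $R_{P'|P}$ is holomorphic and non-zero at $\sigma_\la$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is Lemma \ref{L:key}. In (2), each $\cL_\beta(1,\nu+\la)$ is finite, since none of these factors vanishes. So Lemma \ref{L:poles} gives holomorphy, and (1) gives non-vanishing.
\end{proof}

\section{Eisenstein Series and Complete $L$-functions}\label{S:global}
We return to the global setting of the introduction and assume that $\pi$ is normalized. Put $X=\bbR$ if $\pi$ is self-conjugate, and $X=\emptyset$ otherwise.

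\subsection{Constant terms and Whittaker coefficients}
For a $K$-finite $f=\otimes_vf_v$ in the representation induced from $\pi$, let $E(s,f)$ be the Eisenstein series and let $\cM(s)$ be the global intertwining operator. Put
\[
c(s)=\prod_{i=1}^m\frac{L(is,\pi,r_i)}{L(1+is,\pi,r_i)}.
\]
We recall three standard results.
\begin{itemize}
\item[(G1)] In $\Re(s)\ge0$, the poles of $E(s,f)$ and $\cM(s)f$ are simple and lie in $X\cap\bbR_{>0}$. The residues of $E(s,f)$ are square-integrable modulo the center (\cite[Section 7]{Lan76}, \cite[IV.1.11, IV.3.12]{MW95}).
\item[(G2)] Up to a non-zero constant depending on measures,
\[
\cM(s)f=c(s)\bigotimes_vR(s,\pi_v)f_v.
\]
For $v\notin S$ the operator $R(s,\pi_v)$ sends the normalized spherical vector to the normalized spherical vector (\cite{Lan71}). The analogous formula holds for any Levi subgroup and any pair $P,P'$.
\item[(G3)] If $f_v$ is the normalized spherical vector for $v\notin S$, then the Whittaker coefficient of $E(s,f)$ at the identity, for a suitable generic character, is
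\[
\prod_{v\in S}\Omega_v(s)(f_v)\cdot\prod_{i=1}^mL^S(1+is,\pi,r_i)^{-1}.
\]
The Jacquet functionals $\Omega_v(s)$ are entire and nowhere zero (\cite{CS80}, \cite{Sha81}, \cite{Sha88}).
\end{itemize}

\begin{lm}\label{L:c}
The functions $c(s)$ and $\prod_iL^S(1+is,\pi,r_i)^{-1}$ are holomorphic on $\{\Re(s)\ge0\}\smallsetminus X$. Their poles in $\Re(s)\ge0$ are at most simple.
\end{lm}

\begin{proof}
Fix $s_0$ with $\Re(s_0)\ge0$. For each $v\in S$, Proposition \ref{P:local}(1) provides a matrix coefficient $a_v(s)$ of $R(s,\pi_v)$ that is non-zero or infinite at $s_0$. By (G2), $c(s)\prod_{v\in S}a_v(s)$ is a matrix coefficient of $\cM(s)$. So the order of the pole of $c$ at $s_0$ is at most that of $\cM$, and (G1) applies. For the second function, choose $f_v$ with $\Omega_v(s_0)(f_v)\ne0$ for $v\in S$, and use (G3) and (G1).
\end{proof}

\subsection{Auxiliary groups}\label{SS:aux}
Let $T\subset M$ be the maximal torus of the fixed Borel subgroup. For $2\le i\le m$, let $G_i$ be the quasi-split group with maximal torus $T$ whose coroots are those coroots $\beta^\vee$ of $G$ for which $i$ divides $\langle\tilde\alpha,\beta^\vee\rangle$. Then $M$ is a maximal Levi subgroup of $G_i$, and the associated representations are $r_i,r_{2i},\dots$. There are fewer than $m$ of them. This is Arthur's form of Shahidi's induction (\cite{Art99}, \cite[Proposition 4.3]{Sha02}). By the inductive construction and the uniqueness of the local factors (\cite[Theorem 3.5, Sections 4--7]{Sha90}), $L(s,\pi_v,r_i)$ is the same for $G_i$ as for $G$. The cocharacter $z$ is also the same, so $\pi$ remains normalized.

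\begin{lm}\label{L:aux}
If $\pi$ is self-conjugate for $G_i$, then it is self-conjugate for $G$.
\end{lm}

\begin{proof}
The Weyl group of $G_i$ is a subgroup of that of $G$. By hypothesis, $w_0^{G_i}w_0^M$ is a non-trivial $k$-rational element that preserves the set of simple roots of $M$. As $M$ is maximal in $G$, this element must be $w$. Extend a $k$-pinning of $M$ to $k$-pinnings of $G$ and $G_i$. In either group, the Tits representative of $w$ preserves the pinning of $M$ (\cite[9.3.5]{Spr98}). The two representatives agree on $T$, so they induce the same automorphism of $M$.
\end{proof}

\subsection{The induction}

\begin{prop}\label{P:key}
For every $i$, the function $L(s,\pi,r_i)$ is holomorphic on $\bbC\smallsetminus X$, and $L^S(s,\pi,r_i)$ has no zeros in $\{\Re(s)\ge1\}\smallsetminus X$.
\end{prop}

\begin{proof}
We argue by induction on $m$, for all $(G,M,\pi)$ at once. For $i\ge2$ both assertions follow from the induction hypothesis for $G_i$ and Lemma \ref{L:aux}. For $i=1$, write
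\[
L(s,\pi,r_1)=L(1+s,\pi,r_1)\cdot c(s)\prod_{i\ge2}\frac{L(1+is,\pi,r_i)}{L(is,\pi,r_i)}.
\]
Let $\Re(s)\ge\frac12$ and $s\notin X$. Then $c$ is holomorphic at $s$ by Lemma \ref{L:c}. The numerators in the product are holomorphic. The denominators do not vanish, because $\Re(is)\ge1$ and local factors have no zeros. Thus $L(\cdot,\pi,r_1)$ is holomorphic at $s$ as soon as it is holomorphic at $s+1$. It is holomorphic for $\Re(s)\gg0$, and hence on $\{\Re(s)\ge\frac12\}\smallsetminus X$.

The representation $\pi^\vee$ is normalized and globally generic, and it has the same set $X$. So \eqref{E:FE} gives holomorphy on all of $\bbC\smallsetminus X$.

Finally,
\[
L^S(1+s,\pi,r_1)^{-1}=\prod_{i\ge1}L^S(1+is,\pi,r_i)^{-1}\cdot\prod_{i\ge2}L^S(1+is,\pi,r_i).
\]
On $\{\Re(s)\ge0\}\smallsetminus X$ the first product is holomorphic by Lemma \ref{L:c}. So is the second, since a partial $L$-function is holomorphic wherever the complete one is.
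\end{proof}

\subsubsection{Two corollaries}

\begin{cor}\label{C:bound}
For every place $v$ and every $i$, the factor $L(s,\pi_v,r_i)$ is holomorphic for $\Re(s)\ge1$.
\end{cor}

\begin{proof}
We first reduce to the case $\omega^2\ne1$. Let $\xi$ be the determinant of the action of $M$ on the Lie algebra of $N$. Then $\xi(z(t))=t^n$ with $n>0$. Choose an odd prime $\ell\nmid n$. The group of Hecke characters killed by $\ell$ is infinite, and the group of such characters of $k_v^\times$ is finite. So there is a Hecke character $\chi$ of order $\ell$ with $\chi_v=1$. If $\omega^2=1$, replace $\pi$ by $\pi\otimes(\chi\circ\xi)$. This representation is normalized and globally generic, it has the same component at $v$, and $(\omega\chi^n)^2\ne1$.

Now $X=\emptyset$. Enlarge $S$ so that $v\in S$. By Proposition \ref{P:key},
\[
\prod_{v'\in S}L(s,\pi_{v'},r_i)=L(s,\pi,r_i)/L^S(s,\pi,r_i)
\]
is holomorphic for $\Re(s)\ge1$. No factor on the left has a zero, so each one is holomorphic there.
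\end{proof}

This statement is insensitive to imaginary shifts, so it holds whether or not $\pi$ is normalized.

\begin{cor}\label{C:chamber}
Let $M$ be an arbitrary standard Levi subgroup of $G$, let $\pi$ be a globally generic unitary cuspidal representation of $M(\bbA)$, and let $P,P'\in\cP(M)$. Suppose that $\Re\langle\la,\gamma^\vee\rangle\ge0$ for all $\gamma\in\Sigma(P'|P)$. Then $R_{P'|P}$ is holomorphic and non-zero at $\pi_{v,\la}$ for every $v$.
\end{cor}

\begin{proof}
Apply Corollary \ref{C:bound} to the maximal Levi subgroup $M$ of $M_\gamma$, for each $\gamma\in\Sigma(P'|P)$. It shows that $L(x,\pi_{v,\la},r_{P'|P})$ is finite at $x=1$. Now use Proposition \ref{P:local}(2).
\end{proof}

\section{From $E_7$ to $E_8$}\label{S:E8}
In this section $\pi$ is as in Theorem \ref{T:E6}. For $v\notin S$ let $t_v\in\hat H$ be its Satake parameter, and let $q_v$ be the size of the residue field. The Hecke character $\omega$ corresponds to the character of $\hat H$ that is $t\mapsto t^3$ on scalars. Let $\pi'$ be the twist of $\pi^\vee$ by $\omega\circ\tilde\alpha$. It again satisfies the hypotheses of Theorem \ref{T:E6}.

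By Corollary \ref{C:bound} for $\pi$ and $\pi^\vee$, the eigenvalues of $r(t_v)$ have absolute value strictly between $q_v^{-1}$ and $q_v$. Together with the same corollary at $v\in S$, this gives
\begin{equation}\label{E:conv}
L(s,\pi,r)\text{ is finite and non-zero for }\Re(s)>2.
\end{equation}
We will use the following fact twice (\cite{BM94}): if an irreducible spherical representation of a split group is generic, then no root takes the value $q_v$ on its Satake parameter.

\subsection{A bigrading}
Let $G'$ be the split group $E_8$, and let $\fg\supset\ft$ be the Lie algebras of its dual group and dual torus. We identify roots with coroots and use Bourbaki's coordinates. The roots are $\pm\ep_i\pm\ep_j$ and $\frac12(\pm\ep_1\pm\dots\pm\ep_8)$ with an even number of minus signs, and
\[
\alpha_8=\ep_7-\ep_6,\qquad\varpi_8=\ep_7+\ep_8,\qquad\varpi_7=\ep_6+\ep_7+2\ep_8.
\]
Let $\fg(a,b)$ be the subspace on which $\varpi_8$ acts by $a$ and $\varpi_7$ acts by $b$. We call $(a,b)$ the bidegree.

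Let $Q$ be the standard parabolic subgroup whose Levi factor $M'$ has simple roots $\alpha_1,\dots,\alpha_6$. The root $\alpha_8$ is orthogonal to these, so $M'=H\times\alpha_8^\vee(\bbG_m)$. Dually, $\hat H$ is the kernel of $\alpha_8$ in $\hat M'$. The roots of $A_{M'}$ form a system of type $G_2$, and $\hat H$ acts on the positive pieces as follows:
\begin{equation}\label{E:table}
\begin{array}{c|cccccc}
(a,b)&(1,0)&(0,1)&(1,1)&(1,2)&(1,3)&(2,3)\\ \hline
\text{dimension}&1&27&27&27&1&1\\
\text{action}&1&r&r&r^\vee\otimes\omega&\omega&\omega
\end{array}
\end{equation}
Indeed, bracketing with $\fg(1,0)$ identifies $\fg(0,1)$ with $\fg(1,1)$, and the bracket $\fg(0,1)\times\fg(1,2)\to\fg(1,3)$ is a perfect pairing. For real $s_0$ we put
\[
\la_0=\varpi_8+s_0\varpi_7.
\]

\subsection{A residual representation}

\begin{lm}\label{L:residue}
Let $s_0\ge\frac12$ be real. Suppose that $L(s,\pi,r)$ has a pole at $s_0$ and is finite at $1+s_0$, and that $L(s,\pi',r)$ is finite and non-zero at $1+2s_0$. Then for $v\notin S$ the irreducible spherical representation of $G'(k_v)$ with Satake parameter $t_vq_v^{-\la_0}$ is unitary.
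\end{lm}

\begin{proof}
Let $E(\la,f)$ be the Eisenstein series on $G'$ induced from the cuspidal representation $\pi\boxtimes1$ of $M'(\bbA)$, with $\la=x\varpi_8+y\varpi_7$. The only standard parabolic subgroup associate to $Q$ is $Q$ itself. The constant term along $Q$ is a sum of twelve terms, indexed by $Q'\in\cP(M')$. By (G2), up to a constant and translation by a Weyl element, the term for $Q'$ is
\[
\prod_{(a,b)\in\Sigma(Q'|Q)}c_{a,b}(ax+by)\cdot\bigotimes_vR_{Q'|Q}((\pi_v\boxtimes1)_\la)f_v.
\]
Here $c_{a,b}(s)$ is the quotient of the complete $L$-functions attached to $\fg(a,b)$ at $s$ and at $1+s$. By Corollary \ref{C:chamber}, the local operators are holomorphic and non-zero at $\la_0$.

We examine the scalars using \eqref{E:table}. At arguments $\ge1$ the factors at $S$ are finite and non-zero by Corollary \ref{C:bound}, so only partial $L$-functions matter there.
\begin{itemize}
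\item $c_{1,0}(x)$ has a simple pole at $x=1$, coming from the zeta function of $k$.
\item $c_{0,1}(y)=L(y,\pi,r)/L(1+y,\pi,r)$ has a pole at $y=s_0$ by hypothesis. This pole is simple by Lemma \ref{L:c} for $E_7$. In particular $L(1+s_0,\pi,r)\ne0$.
\item $c_{1,1}$ is therefore finite and non-zero at $1+s_0$, by \eqref{E:conv}.
\item $c_{1,2}$ is finite and non-zero at $1+2s_0$, by hypothesis and \eqref{E:conv} for $\pi'$.
\item $c_{1,3}$ and $c_{2,3}$ involve Hecke $L$-functions in their region of convergence.
\end{itemize}
So the constant term of $(x-1)(y-s_0)E(\la,f)$ is holomorphic near $\la_0$. The same then holds for this function itself (\cite[I.4.10, IV.1.9]{MW95}). Let $E^*(f)$ be its value at $\la_0$.

Only for $Q'=\bar Q$ does $\Sigma(Q'|Q)$ contain both simple roots $(1,0)$ and $(0,1)$. Hence only this term survives in the constant term of $E^*(f)$. It is non-zero for a suitable $f$ that is spherical outside $S$. Its exponent is $-\la_0$, and $\la_0$ is strictly dominant. By Langlands' criterion (\cite[I.4.11]{MW95}), $E^*(f)$ is square-integrable.

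For $v\notin S$, the $G'(k_v)$-module generated by $E^*(f)$ is thus a non-zero unitary quotient of the module generated by $f_v$. It is semisimple and is generated by its line of spherical vectors. So it is the irreducible spherical representation with parameter $t_vq_v^{-\la_0}$.
\end{proof}

\subsection{The spherical unitary dual}\label{SS:dual}
Fix a finite place with residue field of size $q$. Write a Satake parameter of $G'$ as $uq^\la$, with $u$ a compact element of the dual torus and $\la\in\ft$ real. Let $\fg_u$ be the subalgebra fixed by $u$. The connected centralizer of $u$ and $\la$ has an open orbit on
\[
V=\{Y\in\fg_u\mid[\la,Y]=Y\}.
\]
Take $e$ in this orbit, together with an $\mathfrak{sl}_2$-triple $(e,h,e^-)$ in $\fg_u$ such that $h\in\ft$ and $[\la,e^-]=-e^-$. Let $\fz$ be the centralizer of the triple in $\fg$, and put
\[
\fz_u=\fz\cap\fg_u,\qquad\nu'=\la-h/2\in\fz_u.
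\]
We need the following special case of the classification of the spherical unitary dual.

\begin{thm}[\cite{BM89}, \cite{BM93}, \cite{Bar10}, \cite{BC09}]\label{T:BC}
Suppose that the irreducible spherical representation with parameter $uq^\la$ is unitary, and that $e$ has type $A_1$, $A_2$ or $A_3$. Then $\nu'$ belongs to the $0$-complementary series of $\fz_u$. That is, $\nu'$ has no central component, no root of $\fz_u$ takes the value $1$ on $\nu'$, and the principal series with parameter $\nu'$ of the graded Hecke algebra of $\fz_u$ is unitary.
\end{thm}

Here \cite{BM89} and \cite{BM93} reduce the question to the graded Hecke algebra of $\fg_u$ with the real parameter $\la$; the centralizer of $u$ is connected, since $E_8(\bbC)$ is simply connected. The main theorem of \cite{BC09}, which incorporates the classical types, is then applied to each simple factor of $\fg_u$. The orbits $A_1$, $A_2$, $A_3$ are not among its exceptions.

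We only use the following consequence:
\begin{equation}\label{E:span}
\nu'\text{ lies in the span of the coroots }\alpha^\vee\text{ of }\fz_u\text{ with }|\alpha(\nu')|<1.
\end{equation}
To see this, choose positive roots of $\fz_u$ for which $\nu'$ is dominant. The module is Hermitian, so $w_0\nu'=-\nu'$. Suppose that $\alpha(\nu')>1$ for a simple root $\alpha$, with fundamental coweight $\varpi_\alpha$. The simple root $-w_0\alpha$ takes the same value. Along the ray $\nu'+t(\varpi_\alpha-w_0\varpi_\alpha)$, $t\ge0$, no root takes the value $1$. So the principal series stays irreducible and Hermitian, and hence unitary. This contradicts the boundedness of unitary spherical parameters. Therefore all simple roots take values in $[0,1)$, which gives \eqref{E:span}.

\subsection{A non-unitarity lemma}

\begin{lm}\label{L:nonunitary}
Let $s_0\ge\frac12$ be real with $s_0\ne1$, and let $v\notin S$. Then the irreducible spherical representation of $G'(k_v)$ with parameter $t_vq_v^{-\la_0}$ is not unitary.
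\end{lm}

\begin{proof}
Write $q=q_v$ and $t_v^{-1}=uq^\nu$. The Weyl group of $E_8$ contains $-1$, so the parameter is conjugate to $uq^\la$ with $\la=\nu+\la_0$. We have $\alpha_8(t_v)=1$, and $\omega$ is unitary. Hence $\nu$ lies in the span of $\alpha_1,\dots,\alpha_6$. By \eqref{E:table} and the bound on $r(t_v)$, the eigenvalues of $\la$ on $\fg(a,b)$ differ from $a+bs_0$ by less than $1$ whenever $(a,b)\ne(0,0)$. In particular,
\begin{equation}\label{E:large}
\text{all eigenvalues of }\la\text{ on }\fg(1,2)\text{ are greater than }1.
\end{equation}

The first step is to put $e$ in a normal form. The space $V$ is bigraded. It has no component in $\fg(0,0)$, because $\pi_v$ is generic. By the above estimate,
\[
V=\fg(1,0)\oplus V_{0,1}\oplus V_{1,1},\qquad V_{a,b}=V\cap\fg(a,b).
\]
Choose $e=e_{1,0}+e_{0,1}+e_{1,1}$ in the open orbit with $e_{1,0}\ne0$. There is a unique $Y\in\fg(0,1)$ with $[Y,e_{1,0}]=-e_{1,1}$. By uniqueness, it is fixed by $u$ and commutes with $\la$. Conjugation by $\exp(Y)$ preserves $V$ and its open orbit, and it removes $e_{1,1}$. So we may assume $e=e_{1,0}+e_{0,1}$.

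The centralizer of $u$ and $\la-\varpi_7$ in $\fg(0,-1)\oplus\fg(0,0)\oplus\fg(0,1)$ is reductive and contains $\ft$. The space $V_{0,1}$ is the abelian nilradical of one of its parabolic subalgebras. By \cite{RRS92}, we can conjugate $e_{0,1}$, by an element of $\hat M'$ centralizing $u$ and $\la$, to a sum of root vectors for pairwise orthogonal roots $\beta_1,\dots,\beta_n$ of bidegree $(0,1)$. This conjugation only rescales $e_{1,0}$.

We have $n\le3$, and for each $n$ the Weyl group of $E_6$ is transitive on such sets of roots (loc.\ cit.). One triple is $\{\ep_6-\ep_5,\ep_6+\ep_5,\ep_8-\ep_7\}$. Its sum $2\varpi_7-3\varpi_8$ is orthogonal to the roots of $E_6$, and hence to $\nu$. Thus $n=3$ would give $3=\sum_j\beta_j(\la)=3s_0$, which is excluded.

After conjugating $u$, $\nu$ and $e$ by the Weyl group of $E_6$, we are in one of the following cases. The last column defines an element $\eta\in\ft$.
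\[
\begin{array}{c|c|c|c|c}
n&\beta_j&\text{type of }e&h/2&\eta\\ \hline
0&\text{none}&A_1&\frac12(\ep_7-\ep_6)&\ep_6+\ep_7+2\ep_8\\
1&\ep_8-\ep_7&A_2&\ep_8-\ep_6&\ep_6+\ep_7+\ep_8\\
2&\ep_6\pm\ep_5&A_3&\ep_6+2\ep_7&\ep_8
\end{array}
\]
In each case $e$ is regular in the Levi subalgebra with simple roots $\alpha_8,\beta_1,\dots,\beta_n$. So $\ft\cap\fz$ is a Cartan subalgebra of both $\fz$ and $\fz_u$. It contains $\nu'$ and $\eta$, and $\langle h,\eta\rangle=0$.

The second step is to locate the positive eigenspaces of $\eta$ on $\fz$. They lie in the sum of the root spaces of $\fg$ for the following set $\Psi$.
\begin{itemize}
\item For $n=0$, take the roots that are orthogonal to $h$ and positive on $\eta$. A root of bidegree $(a,b)$ pairs with $\alpha_8$ to $2a-b$. So $\Psi$ consists of the $27$ roots of bidegree $(1,2)$.
\item For $n=1$, the algebra $\fz$ is simple of type $E_6$ (\cite[Section 13.1]{Car85}). It therefore equals the subalgebra of type $E_6$ generated by the roots orthogonal to $\alpha_8$ and $\beta_1$. So $\Psi$ consists of the $16$ roots $\frac12(\pm\ep_1\pm\dots\pm\ep_5+\ep_6+\ep_7+\ep_8)$.
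\item For $n=2$, take again the roots that are orthogonal to $h$ and positive on $\eta$. These are the $10$ roots $\ep_8\pm\ep_j$ with $j\le5$.
\end{itemize}
In all three cases, every root in $\Psi$ has bidegree $(1,2)$, and the sum of the roots in $\Psi$ is a positive multiple of $\eta$. By \eqref{E:large},
\begin{equation}\label{E:positive}
\langle\nu',\eta\rangle=\langle\la,\eta\rangle>0.
\end{equation}

Now let $\alpha$ be a root of $\fz_u$ with $\alpha(\eta)>0$. Its root vector lies in $\fg(1,2)$ and commutes with $h$, so $\alpha(\nu')>1$ by \eqref{E:large}. Consequently, every root of $\fz_u$ with $|\alpha(\nu')|<1$ vanishes on $\eta$. If the representation were unitary, \eqref{E:span} would give $\langle\nu',\eta\rangle=0$. This contradicts \eqref{E:positive}.
\end{proof}

\section{Proof of the main results}\label{S:proof}

\subsection{Proof of Theorem \ref{T:local}}
Part (1) is Corollary \ref{C:bound}. The assertion about $R(s,\pi_v)$ is Corollary \ref{C:chamber} with $P'=\bar P$. The two operators in (2) differ by the scalar $\prod_iL(1+is,\pi_v,r_i)$, which is finite and non-zero for $\Re(s)\ge0$ by (1).\qed

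\subsection{Proof of Theorem \ref{T:global}}
Proposition \ref{P:key} gives (2), and it shows that all poles are real. There are no poles for $\Re(s)\gg0$, and hence none for $\Re(s)\ll0$ by \eqref{E:FE}. A meromorphic function has finitely many poles in a bounded interval. Boundedness in vertical strips is \cite[Theorem 4.1]{GS01}. Its hypothesis is that the normalized local operators are holomorphic and non-zero for $\Re(s)\ge\frac12$, and Theorem \ref{T:local} supplies this for every pair $(G,M)$.\qed

\subsection{Proof of Theorem \ref{T:E6}}
By Theorem \ref{T:global}, the poles are real and finite in number. By \eqref{E:FE}, it suffices to consider those in $[\frac12,\infty)$. There are three steps. Each is proved for all $\pi$ as in the theorem before we pass to the next.

\subsubsection{No poles in $(\frac12,\infty)$ other than $1$}
Suppose that there is such a pole, and let $s_0$ be the largest. Then $L(s,\pi,r)$ is finite at $1+s_0$. Since $1+2s_0>2$, \eqref{E:conv} shows that $L(1+2s_0,\pi',r)$ is finite and non-zero. So Lemma \ref{L:residue} applies, and it contradicts Lemma \ref{L:nonunitary}.

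In particular, $L(2,\pi,r)$ is finite. The quotient $L(s,\pi,r)/L(1+s,\pi,r)$ has at most a simple pole at $s=1$ by Lemma \ref{L:c}. Hence so does $L(s,\pi,r)$.

\subsubsection{Non-vanishing at $s=2$}
Suppose that $L(2,\pi,r)=0$. Then $L^S(2,\pi,r)=0$, and $\pi$ is self-conjugate by Theorem \ref{T:global}(2). By (G3), for a suitable $f$ that is spherical outside $S$, the Whittaker coefficient of the Eisenstein series on $E_7$ has a pole at $s=1$. By (G1), the residue of this Eisenstein series is square-integrable and has a non-zero Whittaker coefficient.

As at the end of the proof of Lemma \ref{L:residue}, for $v\notin S$ the residue generates the irreducible spherical representation of $E_7(k_v)$ with parameter $t_vq_v^{-\tilde\alpha}$. This representation is therefore generic. So no root takes the value $q_v^{\pm1}$ on its parameter, and hence $1$ is not an eigenvalue of $r(t_v)$.

Since $\omega^2=1$, we can choose $v\notin S$ with $\omega_v=1$. The character $\det r$ corresponds to $\omega^9$, so $\det r(t_v)=1$. Since $w\pi\cong\pi$, the $27$ eigenvalues of $r(t_v)$ are stable under inversion, with multiplicities. Those different from $\pm1$ occur in inverse pairs, and the determinant forces $-1$ to have even multiplicity. As $27$ is odd, $1$ is an eigenvalue. This is a contradiction.

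\subsubsection{No pole at $s=\frac12$}
By the first step, $L(\frac32,\pi,r)$ is finite. By the first two steps for $\pi'$, the value $L(2,\pi',r)$ is finite and non-zero. If $L(s,\pi,r)$ had a pole at $s_0=\frac12$, then Lemma \ref{L:residue} would apply and would contradict Lemma \ref{L:nonunitary}. The theorem follows.\qed

\begin{thebibliography}{RRS92}

\bibitem[Art89]{Art89} J. Arthur, \emph{Intertwining operators and residues I. Weighted characters}, J. Funct. Anal. 84 (1989), 19--84.

\bibitem[Art99]{Art99} J. Arthur, \emph{Endoscopic $L$-functions and a combinatorial identity}, Canad. J. Math. 51 (1999), 1135--1148.

\bibitem[Bar10]{Bar10} D. Barbasch, \emph{The unitary spherical spectrum for split classical groups}, J. Inst. Math. Jussieu 9 (2010), 265--356.

\bibitem[BC09]{BC09} D. Barbasch and D. Ciubotaru, \emph{Whittaker unitary dual of affine graded Hecke algebras of type $E$}, Compositio Math. 145 (2009), 1563--1616.

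\bibitem[BM89]{BM89} D. Barbasch and A. Moy, \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. 98 (1989), 19--37.

\bibitem[BM93]{BM93} D. Barbasch and A. Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. 6 (1993), 611--635.

\bibitem[BM94]{BM94} D. Barbasch and A. Moy, \emph{Whittaker models with an Iwahori fixed vector}, Contemp. Math. 177 (1994), 101--105.

\bibitem[Car85]{Car85} R. W. Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem[CS80]{CS80} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II. The Whittaker function}, Compositio Math. 41 (1980), 207--231.

\bibitem[Che21]{Che21} Y. Cheng, \emph{On the Rankin-Selberg $L$-factors for ${\rm SO}_5\times{\rm GL}_2$}, arXiv:2112.04311.

\bibitem[FL17]{FL17} T. Finis and E. Lapid, \emph{On the analytic properties of intertwining operators I: global normalizing factors}, Bull. Iranian Math. Soc. 43 (2017), 235--277; arXiv:1603.05475.

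\bibitem[GS01]{GS01} S. Gelbart and F. Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. 14 (2001), 79--107.

\bibitem[Gin95]{Gin95} D. Ginzburg, \emph{On standard $L$-functions for $E_6$ and $E_7$}, J. Reine Angew. Math. 465 (1995), 101--131.

\bibitem[HM07]{HM07} V. Heiermann and G. Mui\'c, \emph{On the standard modules conjecture}, Math. Z. 255 (2007), 847--853.

\bibitem[HO13]{HO13} V. Heiermann and E. Opdam, \emph{On the tempered $L$-function conjecture}, Amer. J. Math. 135 (2013), 777--799.

\bibitem[Ike92]{Ike92} T. Ikeda, \emph{On the location of poles of the triple $L$-functions}, Compositio Math. 83 (1992), 187--237.

\bibitem[Kap13]{Kap13} E. Kaplan, \emph{On the gcd of local Rankin-Selberg integrals for even orthogonal groups}, Compositio Math. 149 (2013), 587--636.

\bibitem[Kim99]{Kim99} H. Kim, \emph{Langlands-Shahidi method and poles of automorphic $L$-functions: application to exterior square $L$-functions}, Canad. J. Math. 51 (1999), 835--849.

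\bibitem[Kim00]{Kim00} H. Kim, \emph{Langlands-Shahidi method and poles of automorphic $L$-functions II}, Israel J. Math. 117 (2000), 261--284.

\bibitem[Kim05]{Kim05} H. Kim, \emph{On local $L$-functions and normalized intertwining operators}, Canad. J. Math. 57 (2005), 535--597.

\bibitem[KK11]{KK11} H. Kim and W. Kim, \emph{On local $L$-functions and normalized intertwining operators II; quasi-split groups}, in: On certain $L$-functions, Clay Math. Proc. 13, Amer. Math. Soc., 2011, 265--295.

\bibitem[KS99]{KS99} H. Kim and F. Shahidi, \emph{Symmetric cube $L$-functions for ${\rm GL}_2$ are entire}, Ann. of Math. 150 (1999), 645--662.

\bibitem[Lan71]{Lan71} R. P. Langlands, \emph{Euler products}, Yale University Press, 1971.

\bibitem[Lan76]{Lan76} R. P. Langlands, \emph{On the functional equations satisfied by Eisenstein series}, Lecture Notes in Math. 544, Springer, 1976.

\bibitem[MW95]{MW95} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, Cambridge University Press, 1995.

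\bibitem[RRS92]{RRS92} R. Richardson, G. R\"ohrle and R. Steinberg, \emph{Parabolic subgroups with abelian unipotent radical}, Invent. Math. 110 (1992), 649--671.

\bibitem[Sha81]{Sha81} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981), 297--355.

\bibitem[Sha85]{Sha85} F. Shahidi, \emph{Local coefficients as Artin factors for real groups}, Duke Math. J. 52 (1985), 973--1007.

\bibitem[Sha88]{Sha88} F. Shahidi, \emph{On the Ramanujan conjecture and finiteness of poles for certain $L$-functions}, Ann. of Math. 127 (1988), 547--584.

\bibitem[Sha90]{Sha90} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990), 273--330.

\bibitem[Sha02]{Sha02} F. Shahidi, \emph{Automorphic $L$-functions and functoriality}, Proc. ICM Beijing 2002, Vol. II, 655--666; arXiv:math/0304329.

\bibitem[Spr98]{Spr98} T. A. Springer, \emph{Linear algebraic groups}, second edition, Birkh\"auser, 1998.

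\bibitem[Vog78]{Vog78} D. Vogan, \emph{Gelfand-Kirillov dimension for Harish-Chandra modules}, Invent. Math. 48 (1978), 75--98.

\bibitem[Yam14]{Yam14} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014), 651--732.

\bibitem[Zha97]{Zha97} Y. Zhang, \emph{The holomorphy and nonvanishing of normalized local intertwining operators}, Pacific J. Math. 180 (1997), 385--398.

\end{thebibliography}
\end{document}
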